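# Uniformization of numerical Bogomolov sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L\to\Omega^p_X$ be a line subsheaf of numerical dimension $p$ on a compact Kähler manifold. We show that its kernel is a foliation of codimension $p$ carrying a singular transverse Kähler–Einstein metric. If $X$ is projective and $L$ is nef, or has a birational Zariski decomposition, we prove that this foliation is the intersection of a rational fibration with a transversely Hermitian symmetric foliation, and that $X$ is not special. No assumption is made on $p$ or on the singularities of the foliation.

## 1. Introduction

Let $X$ be a compact Kähler manifold of dimension $n$. A *numerical Bogomolov sheaf* (NBS) is a pseudoeffective line bundle $L$ with a nonzero map $L\to\Omega_X^p$, $p\ge1$, such that the movable intersection product $\langle L^p\rangle$ is nonzero. This is the extremal case, since $\langle L^{p+1}\rangle=0$ always holds [Bo1]. If $\kappa(L)=p$, then $L$ is a *Bogomolov sheaf*. The manifold $X$ is *special* if it has no Bogomolov sheaf [Ca1]. The kernel $\mathcal F\subset T_X$ of an NBS is a possibly singular foliation [De].

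There are two basic sources of examples. One is fibrations of general type. The other is the tautological foliations on irreducible compact quotients of products of bounded symmetric domains, for which $\kappa(L)=-\infty$. Claudon and Touzet expect every NBS to be a combination of the two, and they ask six questions in this direction [CT, §9]. Campana conjectures that a special manifold has no NBS [Ca2, Conjecture 1.9].

**Previous results.** Two cases were understood.

* For $p=1$, the structure theorem is due to Touzet [To1, To2] and Pereira–Rousseau–Touzet [PRT]. Campana's conjecture is proved in [PRT], and transverse finiteness of birational symmetries in [LPRT].
* For $p>1$, the results of [PRT, Theorem E] and [CT] require $\mathcal F$ to be *regular* and to carry a *smooth* transverse Kähler metric of quasi-negative Ricci curvature. Under this hypothesis [CT] proves the decomposition, a foliated form of the theorem of Nadel and Frankel [Na, Fr].

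For singular foliations, it was not known that $\mathcal F$ has codimension $p$.

**New results.** Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. View a local frame $\sigma$ of $L$ as a $p$-form. A singular metric $|\sigma|^2=e^{-\varphi}$ defines a global form
$$S_\varphi=i^{p^2}e^\varphi\,\sigma\wedge\bar\sigma .$$
For currents, $\langle\cdot\rangle$ denotes the non-pluripolar product and the subscript $ac$ the absolutely continuous part.

**Theorem A.** *Let $L$ be any NBS on a compact Kähler manifold. Then $\mathcal F$ has codimension $p$. Moreover, $L$ has a plurisubharmonic (psh) weight $\varphi$ such that $T=dd^c\varphi$ satisfies*
$$\langle T^p\rangle=T_{ac}^p=S_\varphi,\qquad \{S_\varphi\}=\langle L^p\rangle .$$

We say that $L$ satisfies **(ZD)** if, on some smooth projective modification of $X$, the positive part of its divisorial Zariski decomposition [Bo3] is nef. Every nef line bundle satisfies (ZD).

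**Theorem B.** *Let $X$ be projective and let $L$ be an NBS satisfying (ZD). There exist*

* *a rational fibration $\pi:X\dashrightarrow Z$ and a bounded symmetric domain $\mathcal D$ with $\dim Z+\dim\mathcal D=p$,*
* *a dense Zariski open set $U\subset X$, a representation $\rho:\pi_1(U)\to\operatorname{Aut}\mathcal D$, and a $\rho$-equivariant holomorphic submersion $f:\widetilde U\to\mathcal D$,*

*with the following properties.*

1. *The foliation $\ker df$ extends to a foliation $\mathcal G$ on $X$, and $\mathcal F=\ker d\pi\cap\mathcal G$.*
2. *On $U$ the current $T$ is real analytic and equals $\pi^*\omega_Z+f^*\omega_{\mathcal D}$. Here $\omega_{\mathcal D}$ is the invariant Kähler–Einstein metric, and $\omega_Z$ is a Kähler–Einstein metric on a Zariski open subset of $Z$.*
3. *The closure of the monodromy group of a general fibre of $\pi|_U$ contains $\operatorname{Aut}^0\mathcal D$. A very general leaf of $\mathcal F$ is Zariski dense in a fibre of $\pi$.*
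4. *If $\dim\mathcal D>0$, then $\kappa(L)=-\infty$. Otherwise the saturation of $L$ is a Bogomolov sheaf.*

On a projective manifold, $\mathcal F$ has an *algebraic part* [LPT, §2]. This is a rational fibration $a:X\dashrightarrow B$ such that $\mathcal F=a^{-1}\mathcal F_B$, where no positive-dimensional subvariety through a very general point of $B$ is tangent to $\mathcal F_B$. Let **(GM)** be the statement that projective klt pairs of dimension at most $n$ with pseudoeffective log canonical class have good minimal models.

**Theorem C.** *Let $L$ be an NBS on a projective manifold $X$. Assume either (ZD) or (GM). Then the saturation of $a^*K_B$ in $\Omega_X^{\dim B}$ is a Bogomolov sheaf, so $X$ is not special. The birational self-maps of $X$ preserving $\mathcal F$ act on $B$ through a finite group.*

Theorem A answers Questions 1 and 5 of [CT] in full. For projective $X$ and under (ZD), Theorems B and C give the expected decomposition and answer Questions 2, 3 and 4.

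**What is not proved.** I do not prove Theorem B without (ZD) or for non-projective $X$, and it describes Zariski closures of leaves rather than topological closures. A proof of log abundance has recently been announced [OAI]; see also [HL] on good minimal models. Given (GM), Theorem C proves Campana's conjecture for all projective manifolds. I keep (GM) as a hypothesis and use it only in the paragraph of §8 that bears its name.

**Method.** As in [Fr, CT], we study the Killing fields arising from the closure of the holonomy, and we use a harmonic map. The arguments of those papers need compactness, whereas our metric may be incomplete and have unbounded curvature. The main new tool is that the *lifetime of the imaginary flow* of such a Killing field is plurisuperharmonic (§5). This controls the monodromy at infinity and replaces both Nadel's semisimplicity argument and Frankel's Bochner argument.

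Throughout, $\omega$ is a Kähler form and $\ell=n-p$. If $\ell=0$, then $L$ is big, and the theorems follow from [BEGZ, DDL] and §3 with $Y=X$. We assume $\ell>0$.

## 2. Proof of Theorem A

Demailly [De, §2] proves that every psh weight $\varphi$ on $L$ satisfies
$$d\sigma=-\partial\varphi\wedge\sigma. \tag{1}$$
Hence $\bar\partial(e^\varphi\bar\sigma)=0$, and $S_\varphi$ is a closed positive form with bounded coefficients.

Fix a smooth weight $\varphi_0$, and put $\theta=dd^c\varphi_0$ and $\mu=S_{\varphi_0}\wedge\omega^\ell$. The form $\theta\wedge S_\varphi$ is a constant multiple of $\bar\partial$ of the global form $(d\sigma+\partial\varphi_0\wedge\sigma)\wedge e^\varphi\bar\sigma$. Therefore
$$\int_X\theta\wedge S_\varphi\wedge\omega^{\ell-1}=0.\tag{2}$$

Let $V=\langle L^p\rangle\cdot\omega^\ell>0$. For $\varepsilon>0$ the class $\{\theta+\varepsilon\omega\}$ is big, with volume at least $\binom np\varepsilon^\ell V$. By [BEGZ, §6] and [DDL], it contains a positive current $T_\varepsilon=\theta+\varepsilon\omega+dd^cu_\varepsilon$ of full mass with
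$$\langle T_\varepsilon^n\rangle=\tbinom np\varepsilon^\ell e^{u_\varepsilon}\mu .$$
Thus $\int e^{u_\varepsilon}\mu\ge V$. Put $A_\varepsilon=(T_\varepsilon)_{ac}$. The mixed Monge–Ampère inequality [BEGZ, §1], applied locally with constant Kähler forms, gives
$$A_\varepsilon^n\ge\tbinom np\varepsilon^\ell e^{u_\varepsilon}\mu\quad\text{a.e.}\tag{3}$$
Along a sequence $\varepsilon\to0$, we may assume that $u_\varepsilon-\sup u_\varepsilon$ converges in $L^1$ and a.e., and that $\sup u_\varepsilon\to c\in(-\infty,+\infty]$.

Define $t_\varepsilon\ge0$ by $A_\varepsilon\wedge S_{\varphi_0}\wedge\omega^{\ell-1}=\varepsilon t_\varepsilon\mu$. For every psh weight $\varphi$ we have
$$\int_X t_\varepsilon\,S_\varphi\wedge\omega^\ell\le\int_XS_\varphi\wedge\omega^\ell.\tag{4}$$
Indeed, Demailly's regularization (see [Bo2, §2]) gives smooth forms in $\{T_\varepsilon\}$ that converge a.e. to $A_\varepsilon$ and are uniformly bounded below. Apply (2) and Fatou's lemma.

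**The codimension.** At a point $x$ where $\sigma\ne0$, let $k$ be the dimension of $\{\eta\in T_x^*X:\eta\wedge\sigma=0\}$. Then $k\le p$, with equality exactly when $\sigma(x)$ is decomposable. Up to a positive factor, $\varepsilon t_\varepsilon(x)$ is the trace of $A_\varepsilon(x)$ against the Hermitian form $|\eta\wedge\sigma|^2$, which has rank $n-k$.

By (4) and Fatou's lemma, for almost every $x$ both $t_\varepsilon(x)$ and $\operatorname{tr}_\omega A_\varepsilon(x)$ are bounded along a subsequence depending on $x$. Along it, Hadamard's inequality gives $\det A_\varepsilon(x)=O(\varepsilon^{n-k})$. By (3), $e^{u_\varepsilon(x)}=O(\varepsilon^{p-k})$. Hence $k=p$ and $c<\infty$.

So $\mathcal F$ has codimension $p$, and $u_\varepsilon$ converges to a $\theta$-psh function $u$. Put $\varphi=\varphi_0+u$, $T=dd^c\varphi$ and $\nu=e^u\mu$. Then $\nu(X)\ge V$.

**The equation.** Let $Q_\varepsilon\le A_\varepsilon$ be the quotient metric induced by $A_\varepsilon$ on $T_X/\mathcal F$. The eigenvalues of $A_\varepsilon|_{\mathcal F}$ with respect to $\omega$ have mean $\varepsilon t_\varepsilon$. The arithmetic–geometric mean inequality gives
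$$A_\varepsilon^n=\tbinom np Q_\varepsilon^p\wedge A_\varepsilon^\ell\le\tbinom np(\varepsilon t_\varepsilon)^\ell\, Q_\varepsilon^p\wedge\omega^\ell .$$
So $t_\varepsilon^\ell Q_\varepsilon^p\wedge\omega^\ell\ge e^{u_\varepsilon}\mu$.

By Komlós' theorem, the Cesàro means of a subsequence of $(Q_\varepsilon,t_\varepsilon)$ converge a.e. to some $(Q,t)$. Fatou's lemma gives $Q\le T_{ac}$ and $\int t\,d\nu\le\nu(X)$. Since $(t^\ell\det Q)^{1/n}$ is concave in $(Q,t)$, we also have $t^\ell Q^p\ge S_\varphi$. Thus
$$\langle T^p\rangle\ge T_{ac}^p\ge Q^p\ge t^{-\ell}S_\varphi .$$
Since $\{\langle T^p\rangle\}\le\langle L^p\rangle$ by [BEGZ, §1], Jensen's inequality yields
$$V\ge\int\langle T^p\rangle\wedge\omega^\ell\ge\int t^{-\ell}d\nu\ge\nu(X)\ge V .$$
All these inequalities are therefore equalities, and $t=1$. ∎

We write $S=S_\varphi$ from now on. In a flow box where $\sigma\neq0$, choose the frame $\sigma=dz_1\wedge\dots\wedge dz_p$. Then (1) says that every psh weight depends only on $z_1,\dots,z_p$. In particular, $T$ and $S$ are holonomy invariant.

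## 3. Regularity

In §§3–7, $X$ is projective and (ZD) holds. After a modification, $c_1(L)=P+N$, where $P$ is nef and the effective $\mathbb R$-divisor $N$ is the negative part. Every positive current in $c_1(L)$ dominates $[N]$. Hence $\{S\}\le P^p\le\langle L^p\rangle=\{S\}$, and
$$T=T_0+[N],\qquad T_0\ge0,\qquad \langle T_0^p\rangle=S,\qquad\{S\}=P^p.\tag{5}$$
These relations persist under further modifications. For the last one, note that $S$ is an a.e. limit of uniformly bounded smooth closed forms in its class.

**Proposition 1.** *Assume (5). Then $T_0$ has no divisorial component. There is a dense Zariski open set $U$ on which $\mathcal F$ is regular and $T$ is a real analytic transverse Kähler metric with $\operatorname{Ric}T=-T$. Moreover, there are a transversal $\Sigma\to U$ meeting every leaf and a smooth proper function $\lambda:\Sigma\to(-\infty,0]$ with $T+dd^c\lambda\ge0$.*

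*Proof.* Let $\mathcal Y\to\mathrm{Gr}$ be the family of $p$-dimensional linear sections $Y$ of $X$ in a projective embedding. By Fubini's theorem, applied after truncating the potentials, $\langle(T_0|_Y)^p\rangle=S|_Y$ for almost every $Y$. This measure has mass at most $P^p\cdot Y$. By Crofton's formula and (5), its average mass is $P^p\cdot Y>0$. So for almost every $Y$, the current $T_0|_Y$ has full mass in the nef and big class $P|_Y$. Call such $Y$ *good*.

On $\mathcal Y$, the sum of $P$ and an ample class from $\mathrm{Gr}$ is nef and big. Write it as an ample class plus an effective $\mathbb R$-divisor $E$. For general $Y$, put
$$Y^\circ=Y\setminus\big(E\cup N\cup\{\sigma|_Y=0\}\big).$$

Fix a general good $Y$ and a smooth form $\theta_Y$ in $P|_Y$. There are a Kähler form $\omega_Y$ and a function $\psi\le0$, smooth off $E$ with logarithmic poles on $E$, such that $\theta_Y+dd^c\psi\ge\omega_Y$. Write $T_0|_Y=\theta_Y+dd^cw$. Then $w$ is the unique full-mass solution [BEGZ, DDL] of
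$$\langle(\theta_Y+dd^cw)^p\rangle=e^{w+F}\omega_Y^p,\qquad F=\sum c_i\log|s_i|^2+\text{smooth},$$
where $c_i>0$ and the $s_i$ cut out the components of $N|_Y$ and $\{\sigma|_Y=0\}$.

We recall the standard regularity argument (cf. [Pa] and [BEGZ, §5]). Replace $|s_i|^2$ by $|s_i|^2+\varepsilon$ to get $F_\varepsilon\le C$ with $dd^cF_\varepsilon\ge-C\omega_Y$. By the Aubin–Yau theorem, solve
$$\omega_\varepsilon^p=e^{w_\varepsilon+F_\varepsilon}\omega_Y^p,\qquad\omega_\varepsilon=\theta_Y+\varepsilon\omega_Y+dd^cw_\varepsilon>0 .$$
The masses are bounded, so $w_\varepsilon\le C$ by compactness of quasi-psh functions. The minimum principle gives $w_\varepsilon\ge\psi-C$. The Aubin–Yau inequality reads
$$\Delta_{\omega_\varepsilon}\log\operatorname{tr}_{\omega_Y}\omega_\varepsilon\ge-C\operatorname{tr}_{\omega_\varepsilon}\omega_Y .$$
The maximum principle applied to $\log\operatorname{tr}_{\omega_Y}\omega_\varepsilon-(C+1)(w_\varepsilon-\psi)$ then gives $\omega_\varepsilon\le C'e^{-C'\psi}\omega_Y$. By the Evans–Krylov theorem, a subsequence of $w_\varepsilon$ converges smoothly on $Y^\circ$. Its limit has full mass, so it equals $w$. Thus $w$ is smooth on $Y^\circ$, and real analytic there by elliptic regularity.

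Since $P$ is nef, we may replace $\psi$ in the minimum principle by $t\psi$ plus a smooth function, for any $t\in(0,1)$. So $w\ge t\psi-C_t$, and $w$ has zero Lelong numbers. Hence $T_0$ has no divisorial component.

Let $s$ cut out the divisor $Y\setminus Y^\circ$. For small $\delta>0$ and large $C$, the function $\lambda_Y=\psi-w+\delta\log|s|^2-C$ is negative, proper and $T$-psh on $Y^\circ$.

The sets $Y^\circ$ form a Zariski open subset of $\mathcal Y$. Its image $U$ under the smooth map $\mathcal Y\to X$ is Zariski open. Choose a dense sequence of general good sections $Y_j$. By transversality, the plaque through any point of $U$ meets some $Y_j^\circ$. So $T$ is real analytic on $U$, by holonomy invariance. Take $\Sigma=\bigsqcup Y_j^\circ$, and let $\lambda=\lambda_{Y_j}-j$ on $Y_j^\circ$. ∎

We now modify $X$ outside $U$ so that $D=X\setminus U$ is a simple normal crossing divisor.

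## 4. A pseudogroup and an invariant exhaustion

The metric on $\Sigma$ is real analytic, and an isometry $h$ near $x$ is given by $\exp_{h(x)}\circ\, dh_x\circ\exp_x^{-1}$. This gives the following extension property.

**(E)** For every compact $K\subset\Sigma$ there is $\delta>0$ such that every germ of holomorphic isometry with source and target in $K$ extends to the ball of radius $\delta$.

Call a pseudogroup of holomorphic local isometries *saturated* if it is stable under analytic continuation and its set of 1-jets is closed. By (E), the pseudogroup of all holomorphic local isometries is saturated. Let $\mathcal H$ be the smallest saturated pseudogroup containing the holonomy of $\mathcal F|_U$.

By (E), $\mathcal H$ is complete and closed in the sense of Salem. Her theorem [Sa] gives three facts.

* The vector fields whose local flows lie in $\mathcal H$ form a locally constant sheaf of finite-dimensional real Lie algebras $\mathfrak g_x$.
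* Elements of $\mathcal H$ near the identity are exponentials of such fields.
* The $\mathcal H$-orbits are closed submanifolds, whose components are the orbits of these fields.

This sheaf induces a local system on $U$. Let $\mathfrak g$ be its space of sections on $\widetilde U$, and let $\rho:\pi_1(U)\to\operatorname{Aut}\mathfrak g$ be its monodromy, with image $\Gamma$. A Killing field is determined by its 1-jet, so
$$\|\xi\|_x^2=|\xi(x)|^2+|\nabla\xi(x)|^2$$
is an $\mathcal H$-invariant metric on the local system.

**Invariance principle.** *A holonomy invariant real analytic section of a bundle naturally associated with $\Sigma$ and the local system is $\mathcal H$-invariant. The same holds for meromorphic functions.* Indeed, the elements of $\mathcal H$ preserving such an object form a saturated pseudogroup.

Applying this to the flat reduction of the local system to the closure $\overline\Gamma$ gives
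$$\overline\Gamma\supset\operatorname{Int}\mathfrak g.\tag{6}$$

**Lemma 2.** *There is a continuous $\mathcal H$-invariant function $u\le0$ on $\Sigma$ with $T+dd^cu\ge0$, such that each set $\{u\ge-C\}$ lies in the $\mathcal H$-saturation of a compact set.*

*Proof.* Put $u(x)=\sup_{\mathcal Hx}\lambda$. The last assertion holds because $\lambda$ is proper. Near a given point, only germs with target in a fixed compact set $\{\lambda\ge-C\}$ contribute to the supremum. By (E), they extend to a common neighbourhood, with images in a compact set. There $u$ is the supremum of an equicontinuous family of $T$-psh functions $\lambda\circ h$. ∎

## 5. Lifetimes of imaginary flows

A *marking* at $x\in\Sigma$ is a Lie algebra isomorphism $\mathfrak g\to\mathfrak g_x$. Markings extend to nearby points, and $\mathcal H$ acts on marked points. A point of $\widetilde U$ determines a marked point up to holonomy.

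Let $\xi\in\mathfrak g$. A *trajectory* of $J\xi$ from a marked point $x$ consists of finitely many flow segments of $J\xi$, separated by jumps by elements of $\mathcal H$. The marking is continued along segments and pushed forward at jumps. If the total flow time is $s$, composing the flows and jumps gives a germ of biholomorphism $F_{is}$ at $x$.

This germ, together with its final marking, is unique up to left composition with $\mathcal H$. To see this, suppose an element of $\mathcal H$ relates two trajectories at some time. By (E), it conjugates the two flows on a ball whose radius depends only on the two trajectories. So it relates them for a definite further time.

Define the **lifetime** $\tau_\xi(x)\in(0,\infty]$ as the supremum of the total times of trajectories from $x$. It is $\mathcal H$-invariant and lower semicontinuous in $(x,\xi)$, and it decreases at unit speed along trajectories. As a function on $\widetilde U$, it satisfies $\tau_{\rho(\gamma)\xi}(\gamma x)=\tau_\xi(x)$. On the saturation of a compact set there is $C>0$ such that, for all $\xi\neq0$,
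$$\tau_\xi(x)\ge\frac1{C\|\xi\|_x},\qquad \big|d\log\|\xi\|\big|\le C.\tag{7}$$

Trajectories of $\xi$ itself exist for all time, because its local flows lie in $\mathcal H$. Following $J\xi$ and then $\xi$ defines $F_\zeta$ whenever $-\tau_{-\xi}(x)<\operatorname{Im}\zeta<\tau_\xi(x)$. For small $\delta\in\mathbb C$ we have $F_{\zeta+\delta}=F_\zeta\circ\exp(\delta\xi)$ modulo $\mathcal H$.

A *marked map* $\Psi$ on a complex manifold $\Omega$ is a collection of local holomorphic maps to $\Sigma$ with locally constant markings, any two of which differ locally by an element of $\mathcal H$. We shall use two facts.

**(F1)** If $\tau_{\pm\xi}\circ\Psi\ge R$, then $(y,\zeta)\mapsto F_\zeta(\Psi(y))$ is a marked map on $\Omega\times\{|\zeta|<R\}$. This follows from the uniqueness above.

**(F2)** A marked map on $\mathbb C\times\mathbb D^{p-1}$ has identically zero Jacobian. Indeed, the pseudo-volume form $v=\Psi^*T^p$ satisfies $dd^c\log v>0$ and $(dd^c\log v)^p=v$ wherever it is nonzero. So it vanishes by the Ahlfors–Schwarz lemma for volume forms.

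**Proposition 3.** *For every $\xi\in\mathfrak g$, the function $-\tau_\xi$ is psh on $\widetilde U$ or identically $-\infty$.*

*Proof.* Take local coordinates $z$ on $\Sigma$, and write
$$F_\zeta^*T^p=e^{\Phi}\,i^{p^2}dz\wedge d\bar z,\qquad dz=dz_1\wedge\dots\wedge dz_p .$$
By the Einstein equation, $dd^c\Phi$ in the variables $(z,\zeta)$ is the pullback of $T$. Hence $\Phi$ and $\Phi+u\circ F$ are psh. Both are independent of $\operatorname{Re}\zeta$, so they are convex in $s=\operatorname{Im}\zeta$.

Fix $z$ with $\tau=\tau_\xi(z)<\infty$. Put $\phi(s)=\Phi(z,is)$ and $x_s=F_{is}(z)$. We claim that $\phi(s)\to+\infty$ as $s\to\tau$.

Otherwise $\phi$ is bounded on $[0,\tau)$. The convex function $\phi(s)+u(x_s)$ is bounded below, so $u(x_s)$ is bounded below. By Lemma 2, the bounds (7) hold along the whole trajectory. Moreover, $\phi''$ is a constant multiple of $|\xi(x_s)|^2$, the squared speed. Therefore
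$$\log\frac1{\tau-s}\le C+\log\|\xi\|_{x_s}\le C+C\int_0^s\sqrt{\phi''}
\le C+C\Big(\int_0^\tau(\tau-t)\phi''(t)\,dt\Big)^{1/2}\Big(\log\frac\tau{\tau-s}\Big)^{1/2}.$$
The last integral is finite because $\phi$ is bounded. Letting $s\to\tau$ gives a contradiction, which proves the claim.

By convexity in $s$ and continuity in $z$, it follows that $\Phi(z_j,is_j)\to+\infty$ whenever $s_j<\tau_\xi(z_j)$ and $(z_j,s_j)\to(z,s)$ with $s\ge\tau_\xi(z)$.

Over a small ball, take $M>\sup\Phi(\cdot,0)$. On the Hartogs domain $\{|w|<e^{\tau_\xi(z)}\}$, consider the function equal to $M$ for $|w|\le1$ and to $\max(\Phi(z,i\log|w|),M)$ for $|w|\ge1$. It is psh, and it tends to $+\infty$ at boundary points over the ball. So the domain is pseudoconvex, and Hartogs' theorem gives the result. ∎

**Corollary 4.** *(a) If $\xi\ne0$, then $\tau_\xi$ and $\tau_{-\xi}$ are not both identically infinite.*

*(b) The eigenvalues of the local monodromies of $\rho$ around $D$ have modulus one.*

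*Proof.* (a) Otherwise, apply (F1) to a small hypersurface transverse to $\xi$. This contradicts (F2).

(b) Near a general point of $D$, lift to $\{\operatorname{Im}z>0\}\times\mathbb D^{n-1}$, where the local loop $\gamma$ acts by $z\mapsto z+1$. Suppose some eigenvalue has modulus different from one. After possibly inverting $\gamma$, there is $\xi\ne0$ such that $\rho(\gamma)^{-k}\xi\to0$ exponentially. By (7),
$$\tau_{\pm\xi}(\gamma^kx)=\tau_{\pm\rho(\gamma)^{-k}\xi}(x)\ge ce^{ck},$$
locally uniformly in $x$, for some $c>0$. On $\{\operatorname{Im}z>1\}$, a positive superharmonic function dominates the Poisson integral of its values on $\{\operatorname{Im}z=1\}$. Here that integral diverges. So $\tau_{\pm\xi}\equiv\infty$, contradicting (a). ∎

## 6. The splitting

Let $\hat\omega\ge\omega$ be a Poincaré-type metric on $U$. It has finite volume. There are cutoff functions $\chi_j\in C_c^\infty(U)$, eventually equal to $1$ on each compact set, with $d\chi_j$ and $dd^c\chi_j$ uniformly bounded for $\hat\omega$.

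We use the following theorem of Mochizuki, which extends work of Corlette and Jost–Zuo.

**(M)** *Let $G$ be a real reductive linear algebraic group with maximal compact subgroup $K$. Let $\pi_1(U)\to G$ have reductive Zariski closure, and assume that its local monodromies have eigenvalues of modulus one. Then there is an equivariant pluriharmonic map $f:\widetilde U\to G/K$ with $df$ bounded for $\hat\omega$.*

The tame pure imaginary pluriharmonic map is constructed in [Mo2, Part 5] and [Mo3, Appendix]. The eigenvalue condition makes the residues of its Higgs field nilpotent, which gives the bound [Mo1, §4].

We apply (M) with $G=GL(\mathfrak v)$ for a $\rho$-irreducible subspace $\mathfrak v\subset\mathfrak g$, and with $G=\operatorname{Aut}\mathfrak g$, $\mathfrak v=\mathfrak g$, when $\mathfrak g$ is semisimple. In both cases $G/K$ is a totally geodesic space of inner products on $\mathfrak v$. Put $\beta=i\langle\partial f\wedge\bar\partial f\rangle$. This is a closed semipositive form on $U$, with kernel $\ker\partial f$ and with $\beta\le C\hat\omega$. Let $r$ be its maximal rank.

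**Lemma 5.** *Let $f$ be any map as in (M).*

*(a) The map $f$ is constant along $\mathcal F$ and is $\mathcal H$-equivariant.*

*(b) For every $\eta\in\mathfrak v$ and almost every $g\in G$, the psh function $v_g=e^{-\tau_{g\eta}}$ satisfies $\partial v_g\wedge\beta^r=0$.*

*Proof.* (a) The inner product $f_0(x)=\|\cdot\|_x^2$ on $\mathfrak v$ is equivariant and constant along leaves. So $h=(1+\operatorname{dist}(f,f_0)^2)^{1/2}$ is a smooth function on $U$. By nonpositive curvature, it is subharmonic along leaves, and strictly so wherever $df|_{\mathcal F}\ne0$. Its leafwise differential is bounded by $|df|$. Since $S$ is closed, bounded and of top transverse degree,
$$0\le\int\chi_j\,dd^ch\wedge S\wedge\omega^{\ell-1}=-\int d\chi_j\wedge d^ch\wedge S\wedge\omega^{\ell-1}\le C\int_{\operatorname{supp}d\chi_j}\hat\omega^n\longrightarrow0 .$$
Hence $df|_{\mathcal F}=0$. Now apply the invariance principle, first to $\mathfrak v$ and then to the real analytic map $f$.

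(b) By (a), $r\le p<n$. Put $\Theta=\beta^r\wedge\omega^{n-r-1}$. Fix $o\in G/K$ and a Haar measure on $G$, and set
$$k_g(x)=e^{-\operatorname{dist}(go,f(x))^2},\qquad m(x)=\int_Gv_g(x)^2\,k_g(x)\,dg .$$
The function $m$ is bounded and descends to $U$. Since $k_g$ factors through $f$, we have $dk_g\wedge\beta^r=0$, so $k_g\Theta$ is closed. Thus
$$dd^c(m\Theta)=\int_Gk_g\,dd^c(v_g^2)\wedge\Theta\,dg\ \ge\ 2\int_Gk_g\,dv_g\wedge d^cv_g\wedge\Theta\,dg\ \ge\ 0 .$$
On the other hand, $\int\chi_j\,dd^c(m\Theta)=\int m\,dd^c\chi_j\wedge\Theta\to0$. So $dv_g\wedge d^cv_g\wedge\Theta=0$ for almost every $g$, which is (b). ∎

### Step 1: $\mathfrak g$ is semisimple

Suppose not. The last nonzero term of the derived series of the radical contains a $\rho$-irreducible abelian subspace $\mathfrak v\ne0$. By Corollary 4(b), we may apply (M) to it.

Let $\xi\in\mathfrak v$. Its flow acts trivially on $\mathfrak v$, so $df(\xi)=0$. By pluriharmonicity, the section $\partial f(\xi^{1,0})=-\frac i2df(J\xi)$ is killed by $\nabla^{0,1}$. Since $df(J\xi)$ is real, it is parallel. So $|df(J\xi)|^2$ is a constant $\rho$-invariant quadratic form on $\mathfrak v$. If this form is nonzero, it is definite by irreducibility, and we replace $f$ by this constant inner product. In either case we now have $df(\xi)=df(J\xi)=0$ for all $\xi\in\mathfrak v$.

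By Lemma 5(b), for almost every $\xi\in\mathfrak v$ the function $v=e^{-\tau_\xi}$ satisfies $(J\xi)v=0$ where $\beta^r\ne0$. But $(J\xi)v=v$, because lifetimes decrease at unit speed. So $\tau_{\pm\xi}\equiv\infty$ for almost every $\xi$, contradicting Corollary 4(a).

### Step 2: a holomorphic map

By (6), we may apply (M) with $G=\operatorname{Aut}\mathfrak g$. The resulting map $f$ is $\mathfrak g$-equivariant, hence a submersion.

Let $f_i$ be its component in an irreducible factor of $G/K$, with tangent space $\mathfrak p$. By Sampson's theorem, the image $W$ of $\partial f_i$ at any point is an abelian subspace of $\mathfrak p_{\mathbb C}$. Also $W+\overline W=\mathfrak p_{\mathbb C}$. Carlson and Toledo [CaT, §4] prove that an abelian subspace has dimension at most $\frac12\dim\mathfrak p_{\mathbb C}$. They also prove that equality forces the factor to be Hermitian and, unless the factor is the hyperbolic plane, $W$ to be $\mathfrak p^{1,0}$ or $\mathfrak p^{0,1}$.

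For the hyperbolic plane, $W$ is a line, and we must show that it is isotropic. If it is not, write locally $\partial f_i=\alpha\otimes e$ with $\langle e,e\rangle=1$ for the complex bilinear metric. The form $\alpha$ is $\mathfrak g$-invariant. Pairing $d_\nabla\partial f_i=0$ with $e$ gives $d\alpha=0$. So $\alpha$ vanishes on $[\mathfrak g,\mathfrak g]=\mathfrak g$, contradicting equivariance.

Thus $G/K$ is a bounded symmetric domain $\mathcal D$, possibly a point, of dimension $r$. For a suitable invariant complex structure, $f$ is holomorphic. It follows that $\Gamma$ acts holomorphically. Put $\mathcal G=\ker df$.

*Every $\tau_\eta$ is constant along the leaves of $\mathcal G$.* For $\tau_{g\eta}$ with $g$ outside a null set, this follows from Lemma 5(b), because a psh function is determined by its values almost everywhere. Choose such a $g$ close to the identity. Near a given point it is induced by an element of $\mathcal H$, which preserves $\mathcal G$. This gives the assertion for $\eta$.

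### Step 3: stabilizers act trivially on the fibres

Let $x$ be a marked point of $\Sigma$ coming from $\widetilde U$. Let $F\subset\Sigma$ be the local fibre of $f$ through $x$, and let $\mathfrak k\subset\mathfrak g$ be the stabilizer of $f(x)$. We show that every $\xi\in\mathfrak k$ vanishes on $F$.

Both $\xi$ and $J\xi$ are tangent to $F$. On $F$ the functions $\tau_{\pm\xi}$ are constant, and they decrease at unit speed along $\pm J\xi$. So they are infinite on $F$.

Suppose $\xi(x)\ne0$. Take a small $(p-r-1)$-dimensional polydisc $\Omega\subset F$ through $x$ and transverse to $\xi$. By (F1), the complex flow of $\xi$ gives a marked map $\Psi_0$ on $\Omega\times\mathbb C$, tangent to $\mathcal G$.

Choose $\eta_1,\dots,\eta_r\in\mathfrak g$ such that the vectors $df_x(\eta_i)$ form a complex basis. We construct marked maps $\Psi_i$ on $\Omega\times\mathbb C\times\mathbb D_\delta^i$, for some $\delta>0$, whose slices $\Omega\times\mathbb C\times\{w\}$ are tangent to $\mathcal G$.

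Given $\Psi_{i-1}$, the functions $\tau_{\pm\eta_i}\circ\Psi_{i-1}$ are constant on each slice, by Step 2. So they have a positive lower bound after shrinking $\delta$. Define $\Psi_i$ by applying (F1) to $\eta_i$. Its slices are again tangent to $\mathcal G$. Indeed, the real flow of $\eta_i$ preserves this holomorphic foliation, and hence so does its complex flow.

The map $\Psi_r$ has nonzero Jacobian at $(x,0,0)$, contradicting (F2). So $\xi(x)=0$, and the same argument applies at every point of $F$. In particular, a compact ideal of $\mathfrak g$ vanishes everywhere and is therefore zero.

### Step 4: the product structure

By Step 3, the tangent space $\mathcal E_x$ to the $\mathfrak g$-orbit is isomorphic to $\mathfrak g/\mathfrak k$ and is complementary to $T_xF$. The algebra $\mathfrak k$ acts on $T_x\Sigma$ by skew-symmetric maps. It kills $T_xF$ and satisfies $\mathfrak k\cdot\mathcal E_x=\mathcal E_x$. So $\mathcal E_x=(T_xF)^\perp$.

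Hence $\mathcal E$ is a complex subbundle. It is holomorphic, because it is spanned by holomorphic vector fields. An orthogonal holomorphic splitting of the tangent bundle of a Kähler manifold is parallel. So $\Sigma$ is locally a product of Kähler–Einstein manifolds, and
$$T=T_1+T_2,\qquad T_2=f^*\omega_{\mathcal D}.$$
Here $T_1$ is a transverse Kähler–Einstein metric for the regular holomorphic foliation $\overline{\mathcal F}\supset\mathcal F$ on $U$ corresponding to $\mathcal E$. This foliation has codimension $q=p-r$, and $\mathcal F=\overline{\mathcal F}\cap\mathcal G$.

## 7. Algebraicity and the proof of Theorem B

**Both foliations extend to $X$.** Work in a coordinate ball of $X$. Locally on $U$ we can write
$$T_1^q=i^{q^2}e^{\varphi_1}\sigma_1\wedge\bar\sigma_1,\qquad dd^c\varphi_1=T_1,$$
where $\sigma_1=\sum c_I\,dx_I$ is a holomorphic form defining $\overline{\mathcal F}$. Fix $J$ with $c_J\not\equiv0$.

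The function $h=e^{\varphi_1}(|c_I|^2+|c_J|^2)$ is a sum of two coefficients of $T_1^q\le T^q$. So it is well defined off $D$ and integrable. Also $\log h$ is psh. The mean value inequality gives $h\le C\operatorname{dist}(\cdot,D)^{-2n}$. Hence $\log h+2n\log|s_D|$ extends across $D$ as a psh function, where $s_D$ is a local equation of $D$.

It follows that $(c_I/c_J)^*\omega_{FS}\le dd^c\log h$ has locally finite mass. The graph of $c_I/c_J$ therefore has locally finite volume, and Bishop's theorem shows that $c_I/c_J$ is meromorphic across $D$. Thus $\overline{\mathcal F}$ extends to $X$. The same argument with $T_2^r$ extends $\mathcal G$.

**The leaves of $\overline{\mathcal F}$ are algebraic.** They are closed in $U$, because the $\mathcal H$-orbits are closed submanifolds. The germs of $\mathcal H$ with source and target in a compact ball form a compact set, and germs near the identity preserve each local $\mathfrak g$-orbit. So a small transversal $\Omega$ to $\overline{\mathcal F}$ meets each leaf $\mathcal L_y$ in at most $k$ points, for some $k$. By Fubini's theorem,
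$$\int_{y\in\Omega}\Big(\int_{\mathcal L_y}\omega^{n-q}\Big)T_1^q\le k\int_UT_1^q\wedge\omega^{n-q}<\infty .$$
By Bishop's theorem, almost every leaf is algebraic. Since the Hilbert scheme has countably many components, $\overline{\mathcal F}$ is induced by a rational fibration $\pi:X\dashrightarrow Z$. After shrinking $U$, the form $T_1$ descends to $Z$. This proves (1) and (2) of Theorem B.

**Density.** Shrink $U$ so that $\pi|_U$ is a topological fibre bundle. The monodromy group $\Gamma_z$ of a fibre $U_z$ is then normal in $\Gamma$. By (6), the closure of $\Gamma_z\cap\operatorname{Aut}^0\mathcal D$ is normal in the adjoint group $\operatorname{Aut}^0\mathcal D$, so it is a product of simple factors.

If a factor were missing, the corresponding component of $f$ would be a bounded holomorphic map on a finite étale cover of the quasi-projective manifold $U_z$. It would be constant, whereas $f$ is submersive on $U_z$. So no factor is missing.

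By the invariance principle, every rational first integral of $\mathcal F$ factors through $\pi$. The Zariski closure of a very general leaf is cut out by rational first integrals [Bon]. This proves (3).

**Kodaira dimension.** Let $s=g\sigma^m$ be a nonzero section of $L^m$. Since $\frac1m\log|g|^2$ is a psh weight, the real analytic function $|g|^2e^{-m\varphi}$ on $U$ is holonomy invariant. By the invariance principle, it is constant along $\overline{\mathcal F}$. Applying $dd^c\log$ shows that $T$ vanishes along $\overline{\mathcal F}$, so $r=0$.

Conversely, if $r=0$, then $\pi$ is the algebraic part of $\mathcal F$, and the remaining assertion of (4) follows from Theorem C. The proof of Theorem C uses only (1)–(3). ∎

## 8. Proof of Theorem C

Put $b=\dim B\ge p$, and call the original manifold $X_0$. By flattening and resolution, we may assume the following.

* The map $a:X\to B$ is a morphism of projective manifolds.
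* It is smooth over an open set $B^\circ$, as small as needed, whose complement is a simple normal crossing divisor $\bigcup\Delta_i$.
* Every divisor of $X$ whose image in $B$ has codimension at least two is exceptional over $X_0$.

Let $m_i$ be the least multiplicity of a component of $a^*\Delta_i$ dominating $\Delta_i$. Put $\Delta=\sum(1-1/m_i)\Delta_i$, as in [Ca1]. Let $M\subset\Omega^b_{X_0}$ be the saturation of $a^*K_B$. For divisible $m$, sections of $m(K_B+\Delta)$ pull back to sections of $mM$ in codimension one on $X_0$, and hence everywhere. So $M$ is a Bogomolov sheaf as soon as **$K_B+\Delta$ is big**.

Write $K_B=K_{\mathcal F_B}+L_B$, where $L_B=\det N^*_{\mathcal F_B}$ has local frame $\sigma_B$. Campana and Păun [CP] prove that a foliation whose canonical class is not pseudoeffective is tangent to a covering family of rational curves. So $K_{\mathcal F_B}$ is pseudoeffective.

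By holonomy invariance, $S$ descends to a form $S_B=i^{p^2}e^{\varphi_B}\sigma_B\wedge\bar\sigma_B$ on $B^\circ$, with $\varphi_B$ psh. Near a general point of a component of multiplicity $m_i$, the map $a$ has the form $(x_1^{m_i},x_2,\dots,x_b)$. There $|a^*\sigma_B|\ge c|x_1|^{m_i-1}$. Since $S$ is bounded,
$$\varphi_B+\sum(1-1/m_i)\log|s_{\Delta_i}|^2$$
is locally bounded above in codimension one. It therefore extends to a psh weight on $L_B+\Delta$. Let $T_B$ be its curvature current. By Theorem A, $(T_B)_{ac}$ has kernel $\mathcal F_B$ almost everywhere. Also $e^{\varphi_B}$ is locally integrable on $B$, since $(B,\Delta)$ is klt.

### The case (GM)

The class $K_B+\Delta=K_{\mathcal F_B}+(L_B+\Delta)$ contains a positive current $R\ge T_B$. Take a good minimal model. On a common resolution, this class is $\phi^*H+N'$, where $\phi$ is a fibration, $H$ is ample and $N'$ is the negative part. The pullback of $R$ minus $[N']$ is a positive current in $\phi^*H$. So it vanishes on almost every fibre of $\phi$. These fibres are therefore tangent to $\mathcal F_B$. By the definition of $B$, they are points. Hence $K_B+\Delta$ is big.

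### The case (ZD)

We may assume that (5) holds on $X$, that $\pi$ induces a morphism $B\to Z$, and that $f$ and $\rho$ descend to $B^\circ$.

*Step 1: $K_B+E$ is big for some effective $\mathcal F_B$-invariant divisor $E$.*

Let $D_B$ be the union of the invariant components $\Delta_i$. Small loops around a non-invariant component can be taken inside leaves. Their monodromy thus fixes an open subset of $\mathcal D$ and is trivial. So $\rho$ factors through $\pi_1(B\setminus D_B)$.

Suppose $r>0$, and let $B_z$ be a very general fibre of $B\to Z$. On $B_z\setminus D_B$ the monodromy is Zariski dense in a semisimple group, by Theorem B(3). It is also *big*, meaning that it has infinite image on the normalization of every positive-dimensional subvariety through a very general point. Otherwise the bounded map $f$ would be constant on such a subvariety, which would then be tangent to $\mathcal F_B$.

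By [CDY, Theorem A], a quasi-projective manifold with a big Zariski dense representation in a semisimple group is of log general type. So $K_B+D_B$ is big over $Z$. This is trivially true if $r=0$. Take for $E$ the sum of $D_B$ and the pullback of a sufficiently ample effective divisor on $Z$.

*Step 2: for $b>p$ and any ample class $A_1$ on $B$,*
$$P^p\cdot a^*E\cdot a^*A_1^{b-p-1}\cdot\omega^{n-b}=0.\tag{8}$$

Let $v=\log|s_E|^2$, for a smooth metric with curvature $\theta_E$. Since $E$ is invariant, $\partial v\wedge\sigma_B$ is smooth. So $dv\wedge d^cv\wedge S_B$ is integrable.

Take a smooth convex function $\chi$ that vanishes near $-\infty$ and has $\chi'=1$ near $+\infty$. Represent $A_1$ by a Kähler form. Since $S$ is closed on $X$, Stokes' theorem and integration along the fibres of $a$ give
$$\int_B\chi'(v+j)\,\theta_E\wedge S_B\wedge A_1^{b-p-1}=\int_B\chi''(v+j)\,dv\wedge d^cv\wedge S_B\wedge A_1^{b-p-1}.$$
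As $j\to\infty$, the right side tends to zero by dominated convergence. Since $\{S\}=P^p$, this gives (8).

*Step 3: removing $E$.*

Choose an ample $\mathbb Q$-divisor $A$ such that $K_B+E-A$ is pseudoeffective. Choose an ample $A_1$ such that $A_1-A+tE$ is ample for $0\le t\le1$. Take $\omega$ in a very ample class, and let $X'\subset X$ be a general complete intersection of dimension $b$ in that class. On $X'$ put
$$V_m(t)=\operatorname{vol}\big(mP+a^*(A-tE)\big).$$

Since $P^p\cdot a^*A^{b-p}\cdot X'>0$, we have $V_m(0)\ge cm^p$ for some $c>0$. By [BFJ], the derivative of the volume of a big class in the direction of a prime divisor is $b$ times the restricted volume. As long as $V_m(t)>0$, this gives
$$-V_m'(t)\le b\,(mP+a^*A_1)^{b-1}\cdot a^*E\cdot X'=O(m^{p-1}),$$
by (8) and $P^{p+1}=0$. So $V_m(1)>0$ for large $m$.

Now push this big class forward by the generically finite map $X'\to B$, and divide by its degree. By Proposition 1, $T_0$ has no divisorial component. So $P$ is sent to the class of $\mathbf 1_{B^\circ}T_B$, which is at most $L_B+\Delta$. Hence $m(L_B+\Delta)+A-E$ is big, and so is $m(L_B+\Delta)+K_B$. Finally,
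$$(m+1)(K_B+\Delta)=\big(m(L_B+\Delta)+K_B\big)+mK_{\mathcal F_B}+\Delta$$
is big.

### Finiteness

Choose $m$ such that $H=H^0(X_0,mM)$ defines a birational map from $B$ onto its image. Elements $s\in H$ are meromorphic pluricanonical forms on $B$. They satisfy $\int_B|s|^{2/m}<\infty$, as one sees by integrating against $\omega^{n-b}$ on $X$.

Consider the elements of $GL(H)$ given by pullback under a birational self-map of $B$. They form a Zariski closed subgroup. This subgroup preserves the integral above, so it is compact, and hence finite. Birational symmetries of $\mathcal F$ preserve its algebraic part, and therefore act on $B$ through this subgroup. ∎
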